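\documentclass[a4paper]{amsart}
\usepackage{amssymb,esint}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\er}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\I}{{\bf I}_1}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\divo}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\title[Riesz potential gradient bounds for elliptic systems]{Riesz potential gradient bounds for degenerate and singular elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
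We prove that the gradient of a solution to the $p$-Laplacean system with measure data is controlled pointwise by the Riesz potential of the datum, for every $p>1$. The bound holds for all systems with Uhlenbeck structure and bounded ellipticity ratio, with a constant depending only on the dimension of the domain and on the ellipticity bounds. The companion oscillation estimate holds under a mild continuity condition, and we show that it is false in general. As an application, all weak solutions to critical growth systems with potential in $L(n,1)$ are of class $C^1$.
\end{abstract}

\maketitle

\section{Introduction and results}

The subject of this paper is the system
\begin{equation}\label{sys}
-\divo a(Du)=\mu\quad\text{in }\Omega,\qquad a(z)=g(|z|)\frac{z}{|z|},
\end{equation}
where $\Omega\subset\er^n$ is open, $n\ge2$, $u\colon\Omega\to\er^N$, $N\ge1$, and $\mu$ is an $\er^N$-valued Radon measure. The choice $g(t)=t^{p-1}$, $p>1$, gives the $p$-Laplacean system
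\begin{equation}\label{plap}
-\divo(|Du|^{p-2}Du)=\mu .
\end{equation}
For systems \eqref{sys} with $p$-growth and $\mu=V\in L^2$, Duzaar \& Mingione \cite[Theorem 1.3]{DM} bounded $\|Du\|^{p-1}_{L^\infty}$ locally in terms of the supremum of the potential
\[
{\bf P}^V(x,R)=\int_0^R\Big(\vr^{2-n}\int_{B(x,\vr)}|V|^2\,dy\Big)^{1/2}\frac{d\vr}{\vr}.
\]
They deduced that $V\in L(n,1)$ implies Lipschitz continuity when $n>2$. For the Poisson equation more is true: $|Du(x)|$ is controlled by the value at $x$ of the Riesz potential
\[
\I^\mu(x,R)=\int_0^R\frac{|\mu|(B(x,\vr))}{\vr^{n-1}}\,\frac{d\vr}{\vr}.
\]
This makes sense for measures, and $\I^V\le c(n){\bf P}^V$ by H\"older's inequality. We ask whether the linear estimate survives for every system of the class treated in \cite{DM}.

For scalar equations with $p$-growth the answer is known. It is due to Mingione \cite{M1} for $p=2$, to Duzaar \& Mingione \cite{DM2} for $2-1/n<p<2$, to Kuusi \& Mingione \cite{KM1} for $p>2$, and to Dong \& Zhu \cite{DZ} and Nguyen \& Phuc \cite{NP} in the remaining range. Under Orlicz growth, Baroni \cite{Ba} treated superquadratic equations, and Li \& Zhang \cite{LZ} obtained Wolff type bounds for subquadratic ones.

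For systems, Kuusi \& Mingione \cite{KM3} proved the Riesz potential bound for \eqref{plap} with $p>2$. Chlebicka, Kim \& Weidner \cite{CKW} extended it to $g\in C^2$ with $tg'/g\ge p-1>1$ and two-sided bounds on $tg''/g'$. For data in $L(n,1)$, the gradient is continuous in the case of \eqref{plap} \cite{KM2}, and bounded for general $g$ if $n\ge3$ \cite{CM}. Recently Ok \cite{Ok} showed that the $C^{1,\alpha}$-theory of Uhlenbeck \cite{U} for $\mu=0$ needs no continuity of $g'$. To our knowledge the Riesz potential bound was open for the system \eqref{plap} with $p<2$ and, in every growth range, for systems without extra regularity of $g'$. We prove it in all these cases.

\subsection{Results}
Our only assumption is that $g\in C^1((0,\infty))$ is positive and
\begin{equation}\label{asp}
\nu\le\iota(t):=\frac{tg'(t)}{g(t)}\le L\quad\text{for all }t>0,\qquad 0<\nu\le1\le L .
\end{equation}
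We set $g(0)=0$ and $G(t)=\int_0^tg$. A \emph{weak solution} is a distributional solution $u\in W^{1,G}_{\loc}(\Omega,\er^N)$. Measure data call for the following wider class.

\begin{definition}\label{sola}
Let $u$ be measurable and approximately differentiable a.e., with approximate gradient $Du$. It is a \emph{SOLA} (solution obtained as a limit of approximations) to \eqref{sys} if there are weak solutions $u_j$, with data $\mu_j\rightharpoonup\mu$, such that $u_j\to u$ a.e., $a(Du_j)\to a(Du)$ in $L^1_{\loc}$, and $\limsup_j|\mu_j|(B)\le|\mu|(\overline B)$ for every ball $B\Subset\Omega$.
\end{definition}

Every weak solution is a SOLA. For \eqref{plap} with $1<p\le n$ and any finite measure, such solutions are constructed in \cite{DHM}; see also \cite[Section 1.1]{DKM}. At a Lebesgue point $x$ of $a(Du)$, we define $Du(x)$ by requiring $a(Du(x))$ to be the Lebesgue value.

\begin{theorem}[Riesz potential bound]\label{main}
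Let $u$ be a SOLA to \eqref{sys} under assumption \eqref{asp}, and let $B(x,R)\Subset\Omega$. If $\I^\mu(x,R)<\infty$, then $x$ is a Lebesgue point of $a(Du)$ and, for every $\gamma\in(0,1]$,
\begin{equation}\label{riesz}
g(|Du(x)|)\le c\,\I^\mu(x,R)+c\Big(\fint_{B(x,R)}g(|Du|)^\gamma\,dy\Big)^{1/\gamma}.
\end{equation}
The constant $c$ depends only on $n,\nu,L,\gamma$. In particular, \eqref{riesz} holds for \eqref{plap} with $g(t)=t^{p-1}$, for every $p>1$.
\end{theorem}

\begin{remark}
For fields of the form \eqref{sys}, the assumptions of \cite{DM} say that $g(t)/t$ and $g'(t)$ are both comparable to $(s^2+t^2)^{(p-2)/2}$ for some $s\ge0$. They imply \eqref{asp}, so Theorem \ref{main} contains the gradient bound of \cite[Theorem 1.3]{DM}. Since $g(t)^{1/L}/t$ is non-increasing, the choice $\gamma=1/L$ bounds the last term of \eqref{riesz} by $c\,g(\fint_{B(x,R)}|Du|\,dy)$. This is the form used in \cite{KM3,CKW}. The constant does not depend on $N$.
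\end{remark}

\begin{theorem}[Continuity]\label{cont}
Let $u$ be a SOLA to \eqref{sys} under assumption \eqref{asp}. If $\I^\mu(\cdot,\vr)\to0$ locally uniformly as $\vr\to0$, then $Du$ is continuous. This is the case when $\mu\in L(n,1)$ locally, for every $n\ge2$.
\end{theorem}

In the linear theory \eqref{riesz} comes with an oscillation estimate. The same is true here when $\iota$ does not vary abruptly.

\begin{theorem}[Oscillation estimate]\label{oscthm}
There is $\ep_0\equiv\ep_0(n,\nu,L)>0$ with the following property. In the setting of Theorem \ref{main}, assume that for some $\ell\in(0,1]$ the oscillation of $\iota$ on every interval $[te^{-\ell},te^{\ell}]$ is at most $\ep_0$. Then, with $B=B(x,R)$ and $c\equiv c(n,\nu,L,\ell)$,
\begin{equation}\label{oscest}
|a(Du(x))-(a(Du))_B|\le c\,\I^\mu(x,R)+c\fint_B|a(Du)-(a(Du))_B|\,dy .
\end{equation}
In particular, \eqref{oscest} holds for \eqref{plap} for every $p>1$.
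\end{theorem}

The extra assumption in Theorem \ref{oscthm} cannot be dropped.

\begin{theorem}[A counterexample]\label{counter}
Let $n\ge4$ and $N\ge2$. There is a smooth $g$, satisfying \eqref{asp} and with $g(t)/t$ bounded between positive constants, such that no constant $c$ makes \eqref{oscest} true for all $C^1$ weak solutions to \eqref{sys}.
\end{theorem}

We do not decide whether \eqref{asp} alone gives \eqref{oscest} when $n\le3$ or $N=1$.

Finally we consider right hand sides with critical growth. For these, \cite[Theorems 1.4 and 1.6]{DM} provide one locally Lipschitz solution of the Dirichlet problem, when $p\le n$ and both $\|V\|_{L^n}$ and ${\bf P}^V$ are small. We obtain regularity of every solution.

\begin{theorem}[Critical growth]\label{crit}
Let $u$ be a weak solution to \eqref{sys} under assumption \eqref{asp}, with $\mu\in L^1_{\loc}$ and
\[
|\mu|\le(\Gamma+g(|Du|))V,\qquad \Gamma\ge0,\quad V\ge0 .
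\]
There are $\ep_*,c>0$, depending only on $n,\nu,L$, such that for every ball $B\Subset\Omega$
\[
\sup_{x\in B}\int_B\frac{V(y)\,dy}{|x-y|^{n-1}}\le\ep_*\quad\Longrightarrow\quad\|g(|Du|)\|_{L^\infty(B/2)}\le c\fint_B(\Gamma+g(|Du|))\,dy .
\]
If $\I^V(\cdot,\vr)\to0$ locally uniformly, and in particular if $V\in L(n,1)$, then $u\in C^1(\Omega)$.
\end{theorem}

This covers all $W^{1,n}$-solutions of Rivi\`ere's system $-\triangle_nu=|Du|^{n-2}W\cdot Du$ with $W\in L(n,1)$, a case that can also be reached from \cite{KM3}. For antisymmetric $W\in L^n$ and $n\ge3$, solutions can be discontinuous \cite{MS,Sc}.

\subsection{Technical novelties}
As in \cite{DKS}, we work with the oscillation of the flux $a(Du)$. There are two obstacles.

The first is that, for strongly singular growth, the flux controls neither $Du$ nor $u$ in $L^1$. In Section \ref{secapp} we prove a harmonic approximation lemma involving the flux only. The first such lemma for systems with measure data is in \cite{KM3}, and we use vectorial truncations as in \cite{DHM,KM3}. Our version is quantitative and covers all of \eqref{asp}. A level set argument in the style of \cite{CP,M2}, followed by a Lipschitz truncation \cite{AF}, then replaces $u$ by a Lipschitz map up to errors that are linear in $\mu$.

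The second obstacle is that the system cannot be linearized at a matrix $\xi\ne0$ with uniform constants. It is approximated instead by the non-linear model system \eqref{model}, which was introduced for homogeneous problems by Ok \cite{Ok}. With measure data the model system need not obey linear estimates; this is the source of Theorem \ref{counter}. The main new idea is that it does obey them at a set of \emph{levels} $|\xi|$ of definite density. We find these levels with Bourgain's variational inequality (Section \ref{seclev}). The averages of the flux cannot become large without crossing them, and the total length of regular levels that can be crossed is bounded by $\I^\mu$ and the initial oscillation (Section \ref{secmain}).

\section{Preliminaries}

A constant is \emph{universal} if it depends only on $n,\nu,L$. The letter $c$ and the symbol $\approx$ refer to universal constants, and any further dependence is displayed, as in $c(\ep)$. The classical inequalities we use (Sobolev--Poincar\'e, Calder\'on--Zygmund, Kirszbraun's extension) hold for $\er^N$-valued maps with constants independent of $N$. For a ball $B$ of radius $r$, $\lambda B$ is the concentric ball of radius $\lambda r$, $(F)_B$ is the average of $F$, and
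\[
\|F\|_{s,B}=\Big(\fint_B|F|^s\Big)^{1/s},\qquad E(F,B)=\|F-(F)_B\|_{1,B},\qquad m(B)=\frac{|\mu|(\overline B)}{r^{n-1}} .
\]
We abbreviate $E(B)=E(a(Du),B)$ and fix
\[
q:=1+1/n<n':=n/(n-1)\le2 .
\]
The map $u(x_0+Rx)/(\lambda R)$ solves a system \eqref{sys} with $g$ replaced by $g(\lambda\,\cdot)/g(\lambda)$. This \emph{scaling} preserves \eqref{asp} and divides the flux, $E$, $m$ and $\I^\mu$ by $g(\lambda)$.

By \eqref{asp}, $\lambda^\nu g(t)\le g(\lambda t)\le\lambda^Lg(t)$ for $\lambda\ge1$, and $G(t)\approx tg(t)$. Hence
\begin{equation}\label{young}
g(t)t'\le\delta^{-1}tg(t)+\delta^\nu t'g(t')\qquad\text{for }\delta\in(0,1).
\end{equation}
Let $W(z)=(g(|z|)/|z|)^{1/2}z$ and $\D(z,z')=\langle a(z)-a(z'),z-z'\rangle$. With $t=|z|+|z'|$ one has (see \cite{DE})
\begin{equation}\label{mon}
|a(z)-a(z')|\approx\frac{g(t)}t|z-z'|,\qquad \D(z,z')\approx\frac{g(t)}t|z-z'|^2\approx|W(z)-W(z')|^2 .
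\end{equation}
If $g(1)=1$ and $\delta\in(0,1)$, distinguishing $|z-z'|\le\delta$ from $|z-z'|>\delta$ gives
\begin{equation}\label{stab}
|a(z)-a(z')|\le c\delta^\nu\big(1+g(|z|)+g(|z'|)\big)+c\delta^{-1}\D(z,z').
\end{equation}

We use two standard facts from \cite[Chapter 6]{G}. The first is the \emph{iteration lemma}: if a bounded $\varphi\geq0$ satisfies $\varphi(\vr)\le\varphi(r)/2+\mathcal B(r-\vr)^{-\beta}$ for $1/2\le\vr<r\le3/4$, then $\varphi(1/2)\le c(\beta)\mathcal B$. The second follows from Caccioppoli's inequality and Gehring's lemma.

\begin{lemma}\label{gehring}
Let $w\in W^{1,2}(B,\er^N)$ and $\divo\Sigma=0$ in $B$, with $|\Sigma|\le c_0|Dw|$ and $|Dw|^2\le c_0\langle\Sigma,Dw\rangle$. Then $\|Dw\|_{q_*,B/2}\le c\|Dw\|_{1,B}$, where $q_*\in(2,4]$ and $c$ depend only on $n,c_0$.
\end{lemma}

We apply it only with universal $c_0$, so $q_*$ is universal.

\subsection{The model system}
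Let $|\xi|=g(1)=1$. Put $f(h)=\log g(e^h)-h$ for $|h|\le1$, and extend $f$ continuously by constants. Then $f(0)=0$ and $f'\in J:=[\nu-1,L-1]$. The model system is
\begin{equation}\label{model}
\divo A(Dw)=0,\qquad A(Z):=Z+f(\langle\xi,Z\rangle)\xi .
\end{equation}
The field $A$ is $L$-Lipschitz and $\langle A(Z)-A(Z'),Z-Z'\rangle\ge\nu|Z-Z'|^2$. For $|Z|\le1/2$ we have $a(\xi+Z)=e^{f(\log|\xi+Z|)}(\xi+Z)$ and $\log|\xi+Z|=\langle\xi,Z\rangle+O(|Z|^2)$. Together with \eqref{mon}, this shows that for $Z$ in any ball of universal radius
\begin{equation}\label{taylor}
|a(\xi+Z)-a(\xi)-A(Z)|\le c|Z|^2,\qquad|a(\xi+Z)-a(\xi)|\approx|Z| .
\end{equation}

\subsection{Smoothing}
We say that we are in the \emph{regular setting} on a ball $B$ if $g$ is linear near $0$ and near $\infty$, $\mu\in L^\infty(B)$, and $u\in W^{1,2}(B,\er^N)$ solves \eqref{sys} in $B$. These properties are used only qualitatively.

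\begin{lemma}\label{smooth}
Let $u$ be a weak solution and $B\Subset\Omega$. There are $(g_j,\mu_j,u_j)$ in the regular setting on $B$ such that $g_j$ satisfies \eqref{asp}, $g_j=g$ on $[1/j,j]$, $a_j(Du_j)\to a(Du)$ in $L^1(B)$, and $\limsup_j|\mu_j|(B)\le|\mu|(\overline B)$.
\end{lemma}

\begin{proof}
We may assume $g(1)=1$. Define $g_j$ by $g_j(1)=1$ and $tg_j'/g_j=1+\chi_j(\iota-1)$, where $\chi_j\in C_c((0,\infty),[0,1])$ equals $1$ on $[1/j,j]$. Let $u^\ep,\sigma^\ep$ be mollifications of $u$ and $a(Du)$, and let $G^*$ be the conjugate of $G$. Both $\sigma^\ep$ and $a(Du^\ep)$ tend to $a(Du)$ in $L^{G^*}(B)$. Also $g_j\to g$ locally uniformly on $[0,\infty)$. So, if $\ep=\ep_j\to0$ slowly enough, $e_j:=\sigma^\ep-a_j(Du^\ep)$ satisfies $\int_BG_j^*(|e_j|)\to0$ and $\int_B|e_j|\to0$, while $\int_BG_j(|Du^\ep|)$ stays bounded.

Let $u_j\in u^\ep+W^{1,2}_0(B)$ solve $-\divo a_j(Du_j)=\mu_j:=-\divo\sigma^\ep$; note that $\mu_j$ is a mollification of $\mu$. Testing with $u_j-u^\ep$ gives, for every $\delta>0$,
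\[
\int_B\D_j(Du_j,Du^\ep)\le\delta\int_B\big(G_j(|Du_j|)+G_j(|Du^\ep|)\big)+c(\delta)\int_BG_j^*(|e_j|).
\]
By \eqref{mon}, $G_j(|z|)\le c\D_j(z,z')+cG_j(|z'|)$. Hence $\int_BG_j(|Du_j|)$ is bounded and the left hand side tends to zero. Now \eqref{stab} gives $a_j(Du_j)-a_j(Du^\ep)\to0$ in $L^1(B)$.
\end{proof}

The next lemma is a version, for the flux and in $L^1$, of results of Ok \cite{Ok}. It is proved in Section \ref{app}.

\begin{lemma}\label{hom}
Let $B$ be a ball. Let either $\Sigma=A(Dh)$, with $h\in W^{1,2}(B)$ solving \eqref{model}, or $\Sigma=a(Dv)$, with $v$ solving $\divo a(Dv)=0$ in the regular setting. There is a universal $\alpha>0$ such that, for all $Z\in\er^{Nn}$ and $\vr\le1/2$,
\begin{equation}\label{decay}
\osc_{\vr B}\Sigma\le c\vr^\alpha\|\Sigma-Z\|_{1,B},\qquad\sup_{B/2}|\Sigma-Z|\le c\|\Sigma-Z\|_{1,B}.
\end{equation}
\end{lemma}

\section{Harmonic approximation of the flux}\label{secapp}

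In this section we work in the regular setting. Let $\psi$ be bounded, non-decreasing and piecewise linear, with $\psi(0)=0$, and let $y\in\er^N$. The Jacobian of $\zeta\mapsto\psi(|\zeta|)\zeta/|\zeta|$ is symmetric, with eigenvalues $\psi'(|\zeta|)$ and $\psi(|\zeta|)/|\zeta|$. We test \eqref{sys} with this map of $u-y$, times a cut-off function. Writing $\omega=|u-y|$, we get for $\vr<r\le1$
\begin{equation}\label{test}
\int_{B_\vr}\min\Big\{\psi'(\omega),\frac{\psi(\omega)}\omega\Big\}G(|Du|)\le c\|\psi\|_\infty\Big(|\mu|(B_1)+\frac1{r-\vr}\int_{B_r\cap\{\psi(\omega)>0\}}g(|Du|)\Big).
\end{equation}
Throughout the section $\chi(t)=\min\{1,(2-t)_+\}$.

\begin{lemma}\label{centre}
Assume $g(1)=1$, $\|a(Du)\|_{1,B_1}\le2$ and $|\mu|(B_1)\le1$. There are a universal $K\ge1$ and $y\in\er^N$ such that $|B_{3/4}\cap\{|u-y|>K\}|<|B_{1/4}|/2$.
\end{lemma}

\begin{proof}
For $k\ge1$ and any $y$, \eqref{test} with $\psi(t)=\min\{t,2k\}$ gives
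\begin{equation}\label{trunc}
\int_{B_{3/4}\cap\{|u-y|<2k\}}G(|Du|)\le ck .
\end{equation}
Let $U=\chi(|u-y|/k)(u-y)$. Since $t\le\sqrt k+tg(t)/g(\sqrt k)$, we get $\int_{B_{3/4}}|DU|\le ck^{1-\nu/2}$. By Poincar\'e's inequality, $|U-(U)_{B_{3/4}}|\le k/2$ in $B_{3/4}$ outside a set of measure $ck^{-\nu/2}$. As $U=u-y$ where $|u-y|\le k$, the function $Q(k)=\inf_y|B_{3/4}\cap\{|u-y|>k\}|$ satisfies
\[
Q(k/2)\le Q(k)+ck^{-\nu/2}.
\]
Since $Q(k)\to0$ as $k\to\infty$, summing over dyadic $k$ gives $Q(k)\le ck^{-\nu/2}$.
\end{proof}

\begin{lemma}\label{harm}
For every $\ep>0$ there is $v\in W^{1,2}(B/2)$ with $\divo a(Dv)=0$ and
\[
\|a(Du)-a(Dv)\|_{1,B/2}\le\ep\|a(Du)\|_{1,B}+c(\ep)m(B).
\]
\end{lemma}

\begin{proof}
By scaling, it suffices to assume $B=B_1$, $g(1)=1$, $\|a(Du)\|_{1,B_1}\le1$ and $|\mu|(B_1)\le\eta\le1/4$, and to prove that
\begin{equation}\label{goal}
\int_{B_{1/2}}|a(Du)-a(Dv)|\le c\eta^{\nu^2/8}.
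\end{equation}
After adding a constant to $u$, Lemma \ref{centre} holds with $y=0$.

\emph{Step 1: The flux where $|u|$ is large.} For $k\ge1$ and $1/2\le\vr<r\le3/4$ put
\[
Y(k,r)=\eta+\int_{B_r\cap\{|u|>k\}}g(|Du|)\le c .
\]
In this step constants may depend on $r-\vr$, which will be universal. For $l\ge2k$, \eqref{test} with $\psi(t)=\min\{(t-k)_+,4l\}$ gives
\begin{equation}\label{shell}
\int_{B_\vr\cap\{l<|u|<4l\}}G(|Du|)\le c\,l\,Y(k,r).
\end{equation}
Let $k\ge K$. Then $\phi=\min\{(|u|-l)_+,l\}$ vanishes on at least half of $B_\vr$, so $\phi(x)\le c\int_{B_\vr}|D\phi(y)||x-y|^{1-n}dy$ in $B_\vr$. By Jensen's inequality the same holds with $G(\phi)$ and $G(|D\phi|)$ in place of $\phi$ and $|D\phi|$. The weak $(1,n')$ bound for this kernel and \eqref{shell} yield
\[
|B_\vr\cap\{|u|\ge2l\}|\le c\big(lY(k,r)/G(l)\big)^{n'}\le cY(k,r)g(l)^{-n'} .
\]
We use $g(t)\le g(\tau)+tg(t)/\tau$ with $\tau=l^{1+\beta}$ and $\beta=\nu/((n-1)(L+1))$. Since $g(\tau)\le l^{\beta L}g(l)$ and $g(l)\ge l^\nu$,
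\[
\int_{B_\vr\cap\{2l\le|u|<4l\}}g(|Du|)\le cY(k,r)\big(l^{\beta L}g(l)^{1-n'}+l^{-\beta}\big)\le c\,l^{-\beta}Y(k,r).
\]
Summing over $l=2k,4k,\dots$ gives $Y(4k,\vr)\le\eta+ck^{-\beta}Y(k,r)$. We iterate this $\lceil2/\beta\rceil$ times, with equally spaced radii between $5/8$ and $3/4$, and obtain
\begin{equation}\label{Y}
Y(k,5/8)\le c(\eta+k^{-2})\qquad\text{for all }k\ge1 ,
\end{equation}
the bound being trivial for $k\le c$.

Now fix $k=\eta^{-1/2}\geq2$ and let $S=B_{1/2}\cap\{k<|u|<2k\}$. By \eqref{Y}, the integral in \eqref{shell} with $\vr=1/2$ is at most $c(l\eta+1/l)$ for every $l\ge2$. Summing over dyadic $l\le k$ and using \eqref{trunc} for the set $\{|u|<4\}$, we get
\begin{equation}\label{energy}
\int_{B_{1/2}\cap\{|u|<2k\}}G(|Du|)\le c,\qquad\int_SG(|Du|)\le c\sqrt\eta .
\end{equation}

\emph{Step 2: Comparison.} Let $\tilde\chi=\chi(|u|/k)$ and $U=\tilde\chi u$. Let $v$ minimize $\int_{B_{1/2}}G(|Dv|)$ in $U+W_0^{1,2}(B_{1/2})$. By \eqref{energy}, $U$ and $v$ have energy at most $c$. Moreover $|v|\le2k$, because $|U|\le2k$ and projection onto a ball does not increase the energy. Testing \eqref{sys} with $\tilde\chi(U-v)$ gives
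\[
\int_{B_{1/2}}\tilde\chi\langle a(Du),DU-Dv\rangle\le4k\eta+c\int_SG(|Du|)\le c\sqrt\eta .
\]
We have $|a(DU)-\tilde\chi a(Du)|\le cg(|Du|)\one_S$ a.e. The equation for $v$ and \eqref{young} with $\delta=\eta^{1/4}$ then give
\[
\int_{B_{1/2}}\D(DU,Dv)\le c\sqrt\eta+c\int_Sg(|Du|)|DU-Dv|\le c\eta^{\nu/4}.
\]
By \eqref{stab} with $\delta=\eta^{\nu/8}$, $\int_{B_{1/2}}|a(DU)-a(Dv)|\le c\eta^{\nu^2/8}$. Finally, $\int_{B_{1/2}}|a(Du)-a(DU)|\le cY(k,5/8)\le c\eta$, and \eqref{goal} follows.
\end{proof}

Let $\mathcal M$ be the centred maximal operator. For $|\xi|=g(1)=1$ we put
\begin{equation}\label{FF}
F=|a(Du)-a(\xi)|,\qquad\F=\mathcal M(F\one_{B_1}),\qquad\Pi(x)=\int_{B_1}\frac{|\mu(y)|\,dy}{|x-y|^{n-1}} .
\end{equation}
Then $\|\Pi\|_{L^q(B_1)}\le c|\mu|(B_1)$, and $m(B(x,r))\le\Pi(x)$ whenever $B(x,r)\subset B_1$.

\begin{lemma}\label{tail}
There is a universal $c_2\ge1$ such that, for $\ep,\delta\in(0,1)$ and $\Lambda=\max\{\delta,c_2\|F\|_{1,B_1}\}$,
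\[
\|\F\one_{\{\F>\Lambda\}}\|_{L^q(B_{1/2})}\le\ep\|F\|_{L^q(B_1)}+c(\ep,\delta)|\mu|(B_1).
\]
\end{lemma}

\begin{proof}
Let $c_1$ be the constant in \eqref{decay}, $K_1=2^n+2c_1+1$ and $c_2=2K_1100^n$. Fix $\lambda\ge\Lambda/(2K_1)$ and $\ep_1\in(0,1)$, and let $\eta>0$ be chosen below. Put
\[
S_\lambda=\{x\in B_{1/2}:\F(x)>K_1\lambda,\ \Pi(x)\le\eta\lambda\}.
\]
For $x\in S_\lambda$ there is a largest ball centred at $x$ on which $F\one_{B_1}$ has average $\lambda$, and its radius is at most $1/100$. By Vitali's lemma there are disjoint such balls $B^i$ with $S_\lambda\subset\bigcup5B^i$. They satisfy $40B^i\subset B_1$ and $B^i\subset\{\F\ge2^{-n}\lambda\}$. Moreover
\[
\|F\|_{1,40B^i}\le\lambda,\qquad\|a(Du)\|_{1,40B^i}\le(1+2K_1/\delta)\lambda,\qquad m(40B^i)\le\eta\lambda .
\]
If $\eta\equiv\eta(\ep_1,\delta)$ is small, Lemma \ref{harm} gives $v_i$ with $\|a(Du)-a(Dv_i)\|_{1,20B^i}\le2^{-n}\ep_1\lambda$. Hence $\|a(Dv_i)-a(\xi)\|_{1,20B^i}\le(2^n+1)\lambda$ trivially, and in fact $\le2\lambda$ by the maximality of $B^i$. By \eqref{decay}, $|a(Dv_i)-a(\xi)|\le2c_1\lambda$ on $10B^i$.

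Let $y\in5B^i$. On a ball centred at $y$ with radius at least that of $5B^i$, the average of $F\one_{B_1}$ is at most $2^n\lambda$. Smaller balls lie in $10B^i$. So $\F(y)>K_1\lambda$ implies $\mathcal M(|a(Du)-a(Dv_i)|\one_{10B^i})(y)>\lambda$, and the weak $(1,1)$ inequality gives $|S_\lambda\cap5B^i|\le c\ep_1|B^i|$. Therefore
\[
|B_{1/2}\cap\{\F>K_1\lambda\}|\le c\ep_1|\{\F\ge2^{-n}\lambda\}|+|B_1\cap\{\Pi>\eta\lambda\}| .
\]
We multiply by $\lambda^{q-1}$ and integrate over $\lambda\ge\Lambda/(2K_1)$. By the maximal theorem,
\[
\int_{B_{1/2}}\big(\F^q-(\Lambda/2)^q\big)_+\le c\ep_1\int_{B_1}F^q+c\eta^{-q}|\mu|(B_1)^q .
\]
The integrand on the left is at least $\F^q/2$ where $\F>\Lambda$. It remains to choose $\ep_1$ small.
\end{proof}

\section{Regular levels}\label{seclev}

Let $P$ be the orthogonal projection of $L^2(\er^n,\er^{Nn})$ onto gradient fields. For $|\xi|=1$ and scalar $z$, let $Tz=\langle\xi,P(z\xi)\rangle$. This is the Fourier multiplier with symbol $|\xi\omega|^2/|\omega|^2\in[0,1]$. Given a measurable $\beta\colon\er^n\to J$, consider the equation
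\begin{equation}\label{lin}
z+T(\beta z)=y .
\end{equation}
For a constant $\beta_0\in J$ it is equivalent to $z=(I+\beta_0T)^{-1}\big(y+T((\beta_0-\beta)z)\big)$. With $\beta_0=L-1$, the operator $(I+\beta_0T)^{-1}T$ has norm at most $1/L$ on $L^2$, while $|\beta_0-\beta|\le L-\nu$. Hence \eqref{lin} has a unique solution in $L^2$, and $\|z\|_{L^2}\le c\|y\|_{L^2}$.

By Mikhlin's theorem, $P$, $T$ and $(I+\beta_0T)^{-1}$ have universal norms on $L^q$. Summing the Neumann series in $L^2\cap L^q$, we find a universal $\ep_0\in(0,1)$ such that
\begin{equation}\label{linq}
\|\beta-\beta_0\|_{L^\infty}\le\ep_0\ \text{ for some }\beta_0\in J\quad\Longrightarrow\quad\|z\|_{L^q}\le c\|y\|_{L^q}.
\end{equation}
This is the number $\ep_0$ of Theorem \ref{oscthm}.

\begin{definition}\label{reglev}
For $t>0$ and $0<|h|\le1$ let $\sigma_t(h)=h^{-1}\int_0^h\iota(te^r)\,dr$. The level $t$ is \emph{$M$-regular}, $M\in\mathbb N$, if there are numbers $1=\lambda_0\ge\lambda_1\ge\dots\ge\lambda_M=0$ such that $\sigma_t$ has oscillation at most $\ep_0$ on each of the (possibly empty) sets $\{2\lambda_{i+1}<|h|\le\lambda_i\}$.
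\end{definition}

This notion is compatible with scaling and involves only the values of $g$ on $[t/e,et]$. Taking $\lambda_i=2^{-i}$ for $i<M$ shows that
\begin{equation}\label{uc}
\osc_{[te^{-\ell},te^\ell]}\iota\le\ep_0\ \text{ and }\ 2^{1-M}\le\ell\quad\Longrightarrow\quad t\text{ is $M$-regular}.
\end{equation}

\begin{lemma}[Regular levels are plentiful]\label{many}
There is a universal $M_0$ such that every interval $I\subset\er$ of length one contains a set of measure at least $1/2$ of points $\tau$ for which $e^\tau$ is $M_0$-regular.
\end{lemma}

\begin{proof}
Let $\varphi(\tau)=\iota(e^\tau)$ if $\dist(\tau,I)\le1$, and $\varphi=0$ elsewhere. Put $\mathcal A_h(\tau)=h^{-1}\int_0^h\varphi(\tau+r)\,dr$, so that $\sigma_{e^\tau}(h)=\mathcal A_h(\tau)$ for $\tau\in I$ and $0<|h|\le1$. Define
\[
\mathcal V_\pm=\sup_{0<h_0<h_1<\cdots}\Big(\sum_i|\mathcal A_{\pm h_{i+1}}-\mathcal A_{\pm h_i}|^3\Big)^{1/3},\qquad\mathcal Q=\Big(\int_0^\infty|\mathcal A_h-\mathcal A_{-h}|^2\frac{dh}h\Big)^{1/2}.
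\]
Bourgain's variational inequality (\cite[Lemma 3.11]{Bo}, see also \cite{JSW}) states that $\|\mathcal V_\pm\|_{L^2(\er)}\le c\|\varphi\|_{L^2(\er)}$. The same bound holds for $\mathcal Q$ by Plancherel's theorem, since $\mathcal A_h-\mathcal A_{-h}$ has multiplier of modulus $2(1-\cos h\omega)/|h\omega|$.

Given $\tau\in I$, let $\lambda_0=1$. As long as $\lambda_i>0$, let $2\lambda_{i+1}$ be the infimum of all $\lambda\in(0,\lambda_i]$ such that $\sigma_{e^\tau}$ has oscillation at most $\ep_0$ on $\{\lambda<|h|\le\lambda_i\}$. If $e^\tau$ is not $M$-regular, then $\lambda_M>0$. The $M$ intervals $J_i=(\lambda_{i+1},\lambda_i]$ are then disjoint, $\lambda_{i+1}\le\lambda_i/2$, and the oscillation on $J_i\cup(-J_i)$ exceeds $\ep_0$. So for each $i$ one of three things happens: the oscillation on $J_i$ exceeds $\ep_0/4$, or the one on $-J_i$ does, or $|\mathcal A_h(\tau)-\mathcal A_{-h}(\tau)|>\ep_0/4$ for all $h\in J_i$. Therefore
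\[
M\le c\big(\mathcal V_+(\tau)^3+\mathcal V_-(\tau)^3+\mathcal Q(\tau)^2\big).
\]
By Chebyshev's inequality this happens on a set of measure at most $cM^{-2/3}$.
\end{proof}

\begin{lemma}[$L^q$-estimate at a regular level]\label{CZ}
Let $|\xi|=g(1)=1$, and let the level $1$ be $M$-regular. For $H\in L^2\cap L^q(\er^n,\er^{Nn})$, the solution $\phi$ of $\divo A(D\phi)=\divo H$ with $D\phi\in L^2(\er^n)$ satisfies $\|D\phi\|_{L^q}\le c(M)\|H\|_{L^q}$.
\end{lemma}

\begin{proof}
The solution exists by strong monotonicity. With $z=\langle\xi,D\phi\rangle$ we have $D\phi=P(H-f(z)\xi)$, so it suffices to estimate $z$. It solves \eqref{lin} with $y=\langle\xi,PH\rangle$ and $\beta=f(z)/z\in J$ (set $\beta=0$ where $z=0$).

We claim the following. If $0\le\lambda\le\Lambda\le\infty$, $\lambda<\infty$, $\beta_0\in J$, and $|f(h)/h-\beta_0|\le\ep_0$ for $\lambda<|h|\le\Lambda$, then
\begin{equation}\label{descent}
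\|z\one_{\{|z|>\lambda/2\}}\|_{L^q}\le cY,\qquad Y:=\|y\|_{L^q}+\|z\one_{\{|z|>\Lambda\}}\|_{L^q}.
\end{equation}
Let $\tilde\beta=\beta$ on $\{\lambda<|z|\le\Lambda\}$ and $\tilde\beta=\beta_0$ elsewhere. Write $z=z_1+z_2$, where
\begin{align*}
z_1+T(\tilde\beta z_1)&=y-T\big((\beta-\beta_0)z\one_{\{|z|>\Lambda\}}\big),\\
z_2+T(\tilde\beta z_2)&=-T\big((\beta-\beta_0)z\one_{\{|z|\le\lambda\}}\big).
\end{align*}
By \eqref{linq}, $\|z_1\|_{L^q}\le cY$. If $\lambda=0$ then $z_2=0$ and \eqref{descent} follows.

If $\lambda>0$, let $S=\{|z|\le\lambda,\ |z_1|\le\lambda\}$, and let $\beta^*=\beta$ on $S$ and $\beta^*=\tilde\beta$ elsewhere. Then $z_2+T(\beta^*z_2)=-Te$, where
\[
e=(\beta-\beta_0)\big(z_1\one_S+z\one_{\{|z|\le\lambda\}\setminus S}\big),\qquad|e|\le L\min\{|z_1|,\lambda\}.
\]
The $L^2$-estimate gives $\|z_2\|_{L^2}^2\le c\lambda^{2-q}Y^q$. Where $|z|>\lambda/2$ we have $|z|^q\le c|z_1|^q+c\lambda^{q-2}|z_2|^2$, and \eqref{descent} follows.

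Since $|f|\le L$, we may apply \eqref{descent} with $\Lambda=\infty$, $\lambda=L/\ep_0$ and $\beta_0=0$. For $\lambda=\Lambda$ the hypothesis is void, so a universal number of further applications gives $\|z\one_{\{|z|>1\}}\|_{L^q}\le c\|y\|_{L^q}$. Finally, $f(h)/h=\sigma_1(h)-1$ for $0<|h|\le1$. We apply \eqref{descent} with $\Lambda=\lambda_i$ and $\lambda=\min\{2\lambda_{i+1},\lambda_i\}$ for $i=0,\dots,M-1$, and obtain $\|z\|_{L^q}\le c^{M+1}\|y\|_{L^q}$.
\end{proof}

\section{Excess decay}

\begin{proposition}\label{exc}
There is a universal $\theta\in(0,1/64)$ with the following property. Let $u$ be a SOLA, $B\Subset\Omega$ a ball, and $\xi\in\er^{Nn}$ such that $|\xi|$ is $M$-regular. Then, for every $\ep\in(0,1)$,
\begin{equation}\label{excest}
E(\theta B)\le\tfrac14E(B)+\ep\|a(Du)-a(\xi)\|_{1,B}+c(M,\ep)m(B).
\end{equation}
\end{proposition}

\begin{proof}
In Lemma \ref{smooth}, $|\xi|$ is $M$-regular for $g_j$ when $j$ is large. So \eqref{excest} passes from the regular setting to weak solutions, and then to SOLA by Definition \ref{sola}. We therefore work in the regular setting. By scaling, $|\xi|=g(1)=1$, and we use the notation \eqref{FF}.

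\emph{Step 1: A decomposition.} We claim that for each $\ep\in(0,1)$ there is $\delta_0\equiv\delta_0(M,\ep)\in(0,1)$ such that the following holds on every ball $B$ with $\|F\|_{1,B}\le\delta_0$. There are $w_1,w_2\in W^{1,2}(B/8)$ with
\begin{gather}
\|a(Du)-a(\xi)-A(Dw_1)\|_{q,B/8}+\|Dw_2\|_{q,B/8}\le\mathcal R:=\ep\|F\|_{q,B}+c(M,\ep)m(B),\label{d1}\\
\divo\big(A(Dw_1+Dw_2)-A(Dw_2)\big)=0\quad\text{in }B/8,\label{d2}\\
\|Dw_1\|_{q_*,B/16}\le c\big(\|F\|_{1,B}+\mathcal R\big).\label{d3}
\end{gather}
By Lemma \ref{gehring}, \eqref{d3} follows from \eqref{d1} and \eqref{d2}. To prove these, let $B=B_1$ and $\delta_0=\delta/c_2$, with $\delta\in(0,1)$ to be chosen.

Let $\mathcal G$ be the set of Lebesgue points $x\in B_{1/8}$ of $u$ with $\F(x)\le\delta$ and $\Pi(x)\le1$. For $x\in\mathcal G$ and $r\le1/2$, Lemma \ref{centre} applies to $B(x,r)$ after scaling. It gives $y(x,r)\in\er^N$ such that $|u-y(x,r)|\le Kr$ in $B(x,3r/4)$, outside a set of measure less than $|B_{r/4}|/2$. Looking at $B(x,r/4)$, we find
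\[
|y(x,r)-y(x,r/2)|\le2Kr,\qquad|y(x,r)-y(x',r)|\le2Kr\quad\text{if }x'\in\mathcal G,\ r=2|x-x'| .
\]
Since $y(x,r)\to u(x)$ as $r\to0$, the map $u$ is $20K$-Lipschitz on $\mathcal G$. By Kirszbraun's theorem there is a Lipschitz map $w$ on $\er^n$ with $|Dw|\le c$ and $Dw=Du-\xi$ a.e. on $\mathcal G$.

Let $e=a(Du)-a(\xi)-A(Dw)$. On $\mathcal G$, \eqref{taylor} gives $|e|\le cF^2\le c\delta F$. On $B_{1/8}\setminus\mathcal G$,
\[
|e|\le F+c\le c\delta^{-1}\F\one_{\{\F>\delta\}}+c\Pi .
\]
Lemma \ref{tail}, in which now $\Lambda=\delta$ and we take $\delta^2$ for $\ep$, yields
\[
\|e\|_{L^q(B_{1/8})}\le c\delta\|F\|_{L^q(B_1)}+c(\delta)|\mu|(B_1).
\]
Let $\mathcal N$ be the gradient of the Newtonian potential of $\mu\one_{B_1}$, so that $\divo\mathcal N=\mu$ in $B_1$ and $|\mathcal N|\le c\Pi$. With $H=-(\mathcal N+e)\one_{B_{1/8}}\in L^2$ we have $\divo A(Dw)=\divo H$ in $B_{1/8}$. Let $w_2$ be the map $\phi$ of Lemma \ref{CZ}, and let $w_1=w-w_2$. Then \eqref{d2} holds. The left hand side of \eqref{d1} is at most $c(M)\delta\|F\|_{q,B_1}+c(M,\delta)|\mu|(B_1)$, and we choose $\delta$ accordingly.

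\emph{Step 2: A reverse H\"older inequality.} From now on the ball in the statement is $B_1$. For every ball $B\subset B_1$ and every $\ep\in(0,1)$,
\[
\|F\|_{q,B/16}\le c\ep\|F\|_{q,B}+c\|F\|_{1,B}+c(M,\ep)m(B).
\]
If $\|F\|_{1,B}\le\delta_0$, this follows from \eqref{d1} and \eqref{d3}. Otherwise it follows from Lemma \ref{tail} with $\delta=\delta_0$.

For $1/2\le\vr<r\le3/4$, cover $B_\vr$ by balls $B^i/16$, where the $B^i\subset B_r$ have radius $r-\vr$ and bounded overlap. With a universal choice of $\ep$, summation gives
\[
\|F\|_{L^q(B_\vr)}\le\tfrac12\|F\|_{L^q(B_r)}+c(r-\vr)^{-n}\big(\|F\|_{1,B_1}+c(M)m(B_1)\big).
\]
By the iteration lemma,
\begin{equation}\label{rh}
\|F\|_{q,B_{1/2}}\le c\|F\|_{1,B_1}+c(M)m(B_1).
\end{equation}

\emph{Step 3: Approximation.} We claim that for every $\ep_1\in(0,1)$ there is a field $\Sigma$ satisfying \eqref{decay} on $B'=B_{1/32}$ and
\begin{equation}\label{Sig}
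\|a(Du)-\Sigma\|_{1,B'}\le\ep_1\|F\|_{1,B_1}+c(M,\ep_1)m(B_1).
\end{equation}
Let $\ep_2\in(0,1)$ and $\delta_0=\delta_0(M,\ep_2)$. If $\|F\|_{1,B_{1/2}}>\delta_0$, then $\|a(Du)\|_{1,B_1}\le(1+2^n/\delta_0)\|F\|_{1,B_1}$. In this case Lemma \ref{harm} gives \eqref{Sig} with $\Sigma=a(Dv)$.

Otherwise we apply Step 1 on $B_{1/2}$. By \eqref{rh},
\[
\mathcal R\le c\ep_2X,\qquad\|Dw_1\|_{q_*,B'}\le cX,\qquad X:=\|F\|_{1,B_1}+c(M,\ep_2)m(B_1).
\]
By \eqref{d2}, $\divo A(Dw_1)=\divo H'$ with $H'=A(Dw_1)+A(Dw_2)-A(Dw_1+Dw_2)$. Since $A$ is Lipschitz and $A(0)=0$, we have $|H'|\le2L\min\{|Dw_1|,|Dw_2|\}$. Interpolating between $L^q$ and $L^{q_*}$ gives $\|H'\|_{2,B'}\le c\ep_2^\vartheta X$, with a universal $\vartheta\in(0,1)$.

Let $h\in w_1+W^{1,2}_0(B')$ solve \eqref{model}. By monotonicity, $\|Dw_1-Dh\|_{2,B'}\le c\ep_2^\vartheta X$. With \eqref{d1}, this gives \eqref{Sig} for $\Sigma=a(\xi)+A(Dh)$, once $\ep_2$ is small in terms of $\ep_1$.

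\emph{Step 4: Conclusion.} Use \eqref{decay} with $Z=(a(Du))_{B_1}$. For $\theta<1/64$,
\[
E(B_\theta)\le\osc_{B_\theta}\Sigma+c\theta^{-n}\|a(Du)-\Sigma\|_{1,B'}\le c\theta^\alpha E(B_1)+c\theta^{-n}\|a(Du)-\Sigma\|_{1,B'} .
\]
We fix $\theta$ with $c\theta^\alpha\le1/4$, and then $\ep_1$ in terms of $\ep$.
\end{proof}

\section{Theorems \ref{main}--\ref{oscthm}}\label{secmain}

Let $B(x,R)\Subset\Omega$ and $\I^\mu(x,R)<\infty$. Put $r_j=\theta^jR/2$, $B^j=B(x,r_j)$, and
\[
Z_j=(a(Du))_{B^j},\qquad E_j=E(B^j),\qquad m_j=m(B^j).
\]
Then $|Z_{j+1}-Z_j|\le\theta^{-n}E_j$ and $\sum_{i\ge j}m_i\le c\,\I^\mu(x,2r_j)$.

\begin{lemma}[Crossing regular levels]\label{cross}
Let $\mathcal S$ be the closure of a non-empty set of values $g(t)$ with $t$ an $M$-regular level. Put
\[
\kappa=\theta^n/4,\qquad d_j=\dist(|Z_j|,\mathcal S),\qquad e_j=(E_j-\kappa d_j)_+ .
\]
Then
\begin{equation}\label{ej}
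e_{j+1}\le\tfrac34e_j+c(M)m_j,\qquad\sum_{i\ge j}e_i\le4e_j+c(M)\I^\mu(x,2r_j).
\end{equation}
Moreover, if $\Psi$ is a $1$-Lipschitz map on $\er^{Nn}$ that is constant on $\{|Z-Z_j|\le d_j\}$, then
\begin{equation}\label{psi}
|\Psi(Z_{j+1})-\Psi(Z_j)|\le\theta^{-n}e_j .
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{excest} with $\ep=\kappa/4$ and $\xi$ pointing in the direction of $Z_j$ (any direction if $Z_j=0$). We have $\|a(Du)-a(\xi)\|_{1,B^j}\le E_j+\big||Z_j|-g(|\xi|)\big|$. Taking the infimum over the admissible values of $|\xi|$ gives
\[
E_{j+1}\le\tfrac12E_j+\tfrac14\kappa d_j+c(M)m_j .
\]
On the other hand, $\kappa d_{j+1}\ge\kappa d_j-\kappa\theta^{-n}E_j=\kappa d_j-E_j/4$. Subtracting,
\[
E_{j+1}-\kappa d_{j+1}\le\tfrac34(E_j-\kappa d_j)+c(M)m_j,
\]
which gives \eqref{ej}. Finally, $|Z_{j+1}-Z_j|\le\theta^{-n}E_j\le d_j+\theta^{-n}e_j$, and this implies \eqref{psi}.
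\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: Bound for the averages.} Let $\mathcal S$ be the closure of $\{g(t):t\text{ is $M_0$-regular}\}$, and let
\[
\Psi(Z)=\big|\mathcal S\cap[0,|Z|]\big| .
\]
This function is $1$-Lipschitz and constant on $\{|Z-Z_j|\le d_j\}$ for every $j$. Let $|Z|=g(t)>0$. For $\tau\in[\log t-1,\log t]$ we have $\frac{d}{d\tau}g(e^\tau)\ge\nu e^{-L}|Z|$. So Lemma \ref{many} gives
\[
\tfrac12\nu e^{-L}|Z|\le\Psi(Z)\le|Z| .
\]
Summing \eqref{psi} and using \eqref{ej}, we obtain
\begin{equation}\label{avg}
\sup_j|Z_j|\le c\big(|Z_0|+E_0+\I^\mu(x,R)\big)\le c\fint_{B(x,R)}g(|Du|)\,dy+c\,\I^\mu(x,R).
\end{equation}

\emph{Step 2: Lebesgue points.} Let $\Lambda\ge1$ be an upper bound for \eqref{avg}, and let $\delta\in(0,1)$. Since $\iota$ is continuous, \eqref{uc} provides $M\equiv M(g,\delta,\Lambda)$ such that all $t$ with $\delta\le g(t)\le\Lambda$ are $M$-regular. We apply Lemma \ref{cross} again, now with $\mathcal S=[\delta,\Lambda]$ and $\Psi(Z)=(|Z|-\delta)_+Z/|Z|$. Here $d_j=(\delta-|Z_j|)_+$ and $|\Psi(Z)-Z|\le\delta$. Hence
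\begin{equation}\label{cauchy}
E_j\le e_j+\delta,\qquad\sup_{l\ge j}|Z_l-Z_j|\le2\delta+\theta^{-n}\sum_{i\ge j}e_i .
\end{equation}
By \eqref{ej}, $\sum_{i\ge j}e_i\to0$. As $\delta$ is arbitrary, $E_j\to0$ and $Z_j$ converges. Thus $x$ is a Lebesgue point of $a(Du)$, and \eqref{avg} gives \eqref{riesz} for $\gamma=1$.

\emph{Step 3: The case $\gamma<1$.} Scale so that $B(x,R)=B_1$, and let $\sigma=g(|Du|)$. Apply the case $\gamma=1$ on the balls $B(x',r-\vr)$, for a.e. $x'\in B_\vr$. This shows that $\sigma\in L^q_{\loc}$ and that, for $1/2\le\vr<r\le3/4$,
\[
\|\sigma\|_{L^q(B_\vr)}\le c|\mu|(B_{3/4})+c(r-\vr)^{-n}\|\sigma\|_{L^1(B_r)}.
\]
We interpolate $L^1$ between $L^\gamma$ and $L^q$ and use Young's inequality and the iteration lemma. The result is $\|\sigma\|_{q,B_{1/2}}\le c(\gamma)\big(|\mu|(B_{3/4})+\|\sigma\|_{\gamma,B_1}\big)$. Since $|\mu|(B_{3/4})\le c\,\I^\mu(0,1)$, the case $\gamma=1$ on $B_{1/2}$ gives \eqref{riesz}.
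\end{proof}

\begin{proof}[Proof of Theorem \ref{cont}]
Let $x$ range over a compact set and fix $R$ small. The bound \eqref{avg} is uniform in $x$, so $\Lambda$ and $M$ in Step 2 above can be chosen independently of $x$. By \eqref{ej}, $\sum_{i\ge j}e_i\to0$ uniformly. By \eqref{cauchy}, the continuous functions $x\mapsto Z_j$ converge uniformly. So $a(Du)$ is continuous, and hence so is $Du$.

If $\mu\in L(n,1)$, then $\I^\mu(x,\vr)\le c\int_0^{|B_\vr|}\mu^{**}(s)s^{1/n}\,ds/s$, where $\mu^{**}$ is the averaged decreasing rearrangement of $|\mu|$. This tends to zero with $\vr$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{oscthm}]
By \eqref{uc}, all levels are $M$-regular with $M\equiv M(\ell)$. Lemma \ref{cross} applies with $\mathcal S=[0,\infty)$, so that $e_j=E_j$. Therefore
\[
|a(Du(x))-Z_0|\le\theta^{-n}\sum_jE_j\le cE_0+c(\ell)\I^\mu(x,R).
\]
Both $E_0$ and $|Z_0-(a(Du))_{B(x,R)}|$ are at most $cE(B(x,R))$.
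\end{proof}

\section{Theorem \ref{counter}}

\emph{Step 1: A singular solution of a model system.} Write $x=(x',x'')\in\er^2\times\er^2$, and let $D'$, $\triangle'$ act on $x'$. The use of cones adapted to two different operators is suggested by the two-phase examples mentioned in \cite{CDS}.

The circle $\{x'=0\}$ has zero capacity in $S^3$. So for $\varkappa>1$ large, the first Dirichlet eigenvalue of $S^3\cap\{|x''|<\varkappa|x'|\}$ is less than $3$. Write it as $\gamma(\gamma-2)$ with $2<\gamma<3$. The first eigenfunction extends to a positive harmonic function $Y$ in the cone $\{|x''|<\varkappa|x'|\}$. It is homogeneous of degree $-\gamma$, depends only on $|x'|$ and $|x''|$, and vanishes on the boundary away from the origin. Define
\[
\zeta(x)=\begin{cases}Y(x'/\varkappa^2,x'')&\text{if }|x'|>\varkappa|x''|,\\-c_0Y(x'',x')&\text{if }|x'|\le\varkappa|x''|.\end{cases}
\]
In each of the two cones,
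\begin{equation}\label{two}
\triangle\zeta+(\varkappa^4-1)\triangle'\zeta_+=0 .
\end{equation}
Dilations and $O(2)\times O(2)$ act transitively on the interface minus the origin. By Hopf's lemma, we can therefore choose $c_0>0$ so that the conormal derivatives match. Then $\zeta$ is locally Lipschitz and solves \eqref{two} in $\er^4\setminus\{0\}$. The left hand side of \eqref{two} is thus a distribution supported at the origin and homogeneous of non-integer degree. Hence \eqref{two} holds in $\er^4$.

Let $\psi$ be the Newtonian potential with $\triangle\psi=-(\varkappa^4-1)\zeta_+$; it converges because $2<\gamma<4$. By \eqref{two}, $\triangle'\psi-\zeta$ is harmonic in $\er^4$. Being homogeneous of negative degree, it vanishes. Put
\[
w=\sqrt2D'\psi,\qquad\xi=\tfrac1{\sqrt2}\begin{pmatrix}1&0&0&0\\0&1&0&0\end{pmatrix},\qquad L=2\varkappa^4-1,
\]
and $A_0(Z)=Z+(L-1)\langle\xi,Z\rangle_+\xi$. Then $\langle\xi,Dw\rangle=\zeta$ and
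\[
\divo A_0(Dw)=\sqrt2D'\big(\triangle\psi+(\varkappa^4-1)\zeta_+\big)=0 .
\]
The map $w$ is homogeneous of degree $1-\gamma$, and of class $W^{2,s}_{\loc}$ away from the origin for all $s<\infty$.

Let $w_\vr=\chi(|x|/\vr)w$, where $\chi$ is smooth, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. By homogeneity, with $C$ independent of $\vr\le R$,
\begin{equation}\label{cut}
\int_{\{|x|\le2\vr\}}|D^2w_\vr|\le C\vr^{3-\gamma},\qquad\int_{\{|x|\le R\}}|Dw_\vr|\le CR^{4-\gamma}.
\end{equation}
For $n>4$ we regard these maps as independent of the additional variables, and for $N>2$ we add zero components.

\emph{Step 2: The function $g$.} Let $\delta_j=2^{-j}$ for $j\ge2$. Choose a smooth $\iota$ with values in $[1,L]$, equal to $1$ outside the intervals $[4^j,4^j(1+2\delta_j)]$ and equal to $L$ on $[4^j(1+\delta_j^3),4^j(1+\delta_j)]$. Define $g$ by $tg'/g=\iota$ and $g(1)=1$. Since $\sum\delta_j<\infty$, $g(t)/t$ lies between positive constants.

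Suppose that \eqref{oscest} holds for $g$ with some constant. By scaling, it holds with the same constant for $g_j=g(4^j\,\cdot)/g(4^j)$. Let $a_j$ be the corresponding field and put
\[
u_j=\xi x+\delta_j^2w_\vr,\qquad\mu_j=-\divo a_j(Du_j).
\]
By \eqref{taylor}, $\delta_j^{-2}(a_j(Du_j)-a_j(\xi))\to A_0(Dw_\vr)$ locally uniformly. Also $\delta_j^{-2}|\mu_j|\le C|D^2w_\vr|$. We have $|Du_j|=1+\delta_j^2\langle\xi,Dw_\vr\rangle+O(\delta_j^4)$. So $\partial a_j(Du_j)\to\partial A_0(Dw)$ at each point where $|(x',x'')|>2\vr$ and $\zeta\ne0$. Consequently $\delta_j^{-2}\mu_j\to-\divo A_0(Dw)=0$ a.e. in $\{|(x',x'')|>2\vr\}$.

Fix $x_0\in S^3\times\{0\}$ with $\zeta(x_0)\ne0$, and let $\vr<1/4$ and $R\ge2$. Apply \eqref{oscest} to $u_j$ on $B(x_0,R)$, divide by $\delta_j^2$ and let $j\to\infty$. The function $|D^2w_\vr||x-x_0|^{1-n}$ is locally integrable, so dominated convergence and \eqref{cut} give
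\[
|A_0(Dw(x_0))|\le C(R)\vr^{3-\gamma}+CR^{-\gamma}.
\]
Letting $\vr\to0$ and then $R\to\infty$, we get $A_0(Dw(x_0))=0$. Hence $Dw(x_0)=0$, contradicting $\zeta(x_0)\ne0$.\qed

\section{Theorem \ref{crit}}

Let $\sigma=\Gamma+g(|Du|)$. Replacing $V$ by $|\mu|/\sigma\le V$ (and by $0$ where $\sigma=0$), we may assume $\sigma V\in L^1(B)$. Let $R$ be the radius of $B$ and put
\[
d(x)=\dist(x,\partial B),\qquad\tilde\sigma=(d/R)^n\sigma,\qquad\mathcal Th(x)=\int_B\frac{h(y)V(y)}{|x-y|^{n-1}}\,dy .
\]
Apply \eqref{riesz} with $\gamma=1$ on $B(x,d(x)/2)$, where $d\ge d(x)/2$. This gives
\[
\tilde\sigma\le c_3\mathcal T\tilde\sigma+b\quad\text{a.e. in }B,\qquad b=c_3\fint_B\sigma,
\]
with $c_3$ universal. Let $\ep_*=1/(2c_3)$, so that $c_3\mathcal T1\le1/2$. Then $h=(\tilde\sigma-2b)_+$ satisfies $h\le c_3\mathcal Th$. We multiply by $V$, integrate, and use the symmetry of the kernel:
\[
\int_BhV\le\frac12\int_BhV<\infty .
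\]
So $hV=0$ a.e. Then $\mathcal Th=0$ and $h=0$, which is the asserted bound.

If $\I^V(\cdot,\vr)\to0$ locally uniformly, the smallness condition holds on all sufficiently small balls. Then $Du$ is locally bounded, so $|\mu|\le CV$ locally, and Theorem \ref{cont} applies.\qed

\section{Appendix: Proof of Lemma \ref{hom}}\label{app}

Let $B=B_1$. The second inequality in \eqref{decay} follows from the first.

\emph{Step 1: The model system.} The argument is that of \cite{Ok}. By difference quotients, $h\in W^{2,2}_{\loc}$. Let $\zeta=\langle\xi,Dh\rangle$. The system reads $\triangle h=-\divo(f(\zeta)\xi)$. Applying $\langle\xi,D\,\cdot\rangle$ gives
\[
\divo\big((I+f'(\zeta)\xi^T\xi)D\zeta\big)=0,
\]
a scalar equation whose coefficient matrix has eigenvalues in $[\nu,L]$. Write $Z=A(Z_0)$. By De Giorgi's theorem, $[\zeta]_{C^\alpha(B_{3/4})}\le c\|Dh-Z_0\|_{1,B_1}$. We apply Schauder estimates \cite[Theorem 8.32]{GT} to the scalar function $e\cdot(h-Z_0x)$, for each unit vector $e\in\er^N$. This gives $[Dh]_{C^\alpha(B_{1/2})}\le c\|Dh-Z_0\|_{1,B_1}$. Since $A$ is bi-Lipschitz, \eqref{decay} follows.

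\emph{Step 2: The subsolution property.} In the regular setting, $v\in W^{2,2}_{\loc}\cap W^{1,\infty}_{\loc}$, by difference quotients and \cite[Theorem 1.3]{DM} with $p=2$. As in \cite{U,DSV}, test the system differentiated in $x_s$ with $\varphi D_sv$ and sum over $s$. This gives, weakly,
\begin{equation}\label{sub}
\divo\big({\bf a}\,D[G(|Dv|)]\big)\ge c^{-1}|D[W(Dv)]|^2,\qquad{\bf a}_{ij}=\delta_{ij}+(\iota(|Dv|)-1)\frac{D_iv\cdot D_jv}{|Dv|^2}.
\end{equation}
The eigenvalues of ${\bf a}$ lie in $[\nu,L]$. We use the local maximum principle for subsolutions with exponent $\nu/(1+\nu)$. If $g(1)=1$, then $G(t)^{\nu/(1+\nu)}\le1+g(t)$, and therefore
\begin{equation}\label{lip}
\|a(Dv)\|_{1,B_1}\le2\quad\Longrightarrow\quad\sup_{B_{1/2}}|Dv|\le c .
\end{equation}

\emph{Step 3: Decay of the excess.} Write $E(\vr)=E(a(Dv),B_\vr)$ and $Z_1=(a(Dv))_{B_1}$. We show that $E(\vr)\le E(1)/2$ for some $\vr\in[\theta_0,1/8]$, with $\theta_0>0$ universal. Iteration then gives $E(\vr)\le c\vr^\alpha E(1)$, possibly with a smaller $\alpha$. The same holds at every centre, and Campanato's theorem yields \eqref{decay}. We may assume $E(1)>0$. Let $\delta\in(0,1)$ be chosen below.

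Suppose first that $E(1)\le\delta|Z_1|$. Scale so that $Z_1=a(\xi)$ with $|\xi|=g(1)=1$, and let $w=v-\xi x$. By \eqref{lip} and \eqref{mon}, Lemma \ref{gehring} applies on $B_{1/2}$ to $w$ and the field $a(Dv)-a(\xi)$. It gives $\|Dw\|_{q_*,B_{1/4}}\le cE(1)$. By \eqref{taylor},
\[
|a(Dv)-a(\xi)-A(Dw)|\le c|Dw|^{q_*/2}.
\]
Let $h\in w+W_0^{1,2}(B_{1/4})$ solve \eqref{model}. By monotonicity, $\|a(Dv)-a(\xi)-A(Dh)\|_{2,B_{1/4}}\le cE(1)^{q_*/2}$. Step 1 now gives
\[
E(\vr)\le c\big(\vr^\alpha+\vr^{-n}\delta^{q_*/2-1}\big)E(1)\qquad\text{for }\vr\le1/8 .
\]
We fix $\vr$ and then $\delta$, both universal, so that the factor is at most $1/2$.

Suppose now that $E(1)>\delta|Z_1|$. Scale so that $\|a(Dv)\|_{1,B_1}=g(1)=1$; then $E(1)\ge\delta/2$. By \eqref{sub} and \eqref{lip}, $U=\sup_{B_{1/2}}G(|Dv|)-G(|Dv|)$ is a supersolution in $B_{1/2}$ with $0\le U\le c$. Let $\lambda=-\divo({\bf a}DU)$ be its Riesz measure. The lower potential estimate \cite[Theorem 1.6]{KiM} states that $\int_0^{1/8}\vr^{2-n}\lambda(B_\vr)\,d\vr/\vr\le cU(0)$. With \eqref{sub} and Poincar\'e's inequality, we get
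\[
\int_0^{1/8}\|W(Dv)-(W(Dv))_{B_\vr}\|_{2,B_\vr}^2\frac{d\vr}\vr\le c .
\]
So for some $\vr\in[\theta_0,1/8]$ the integrand is at most $c/|\log(8\theta_0)|$. Apply \eqref{mon} and \eqref{stab} with $z=Dv$ and $W(z')=(W(Dv))_{B_\vr}$. For every $\delta_1\in(0,1)$ we obtain
\[
E(\vr)\le c\delta_1^\nu+\frac{c}{\delta_1|\log(8\theta_0)|}.
\]
Choosing $\delta_1$ and then $\theta_0$ small gives $E(\vr)\le\delta/4\le E(1)/2$.\qed

\end{document}
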